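\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\QED}{\hfill$\blacksquare$\par\medskip}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Byzantine Agreement against Adaptive Non-Rushing Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study synchronous Byzantine agreement among $n$ parties who have no private channels, no trusted setup and no cryptography. The adversary is computationally unbounded, sees the entire past, and corrupts parties adaptively. Its one limitation is that it is {\em non-rushing}: it chooses its move in each round before the coins of that round are tossed. Chor and Coan gave a protocol for this model in 1985. Against a linear number of faults it takes $O(n/\log n)$ expected rounds, and to our knowledge this bound has not been improved.

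We give a protocol that tolerates the optimal number $t<n/3$ of faults and takes $O(\log n)$ expected rounds. It never errs, and it uses polynomial computation and communication. With probability $1-1/\mathrm{poly}(n)$ it ends within $O(\log n\log\log n)$ rounds. By a classical lower bound, this is optimal up to a factor $O((\log\log n)^2)$.

The proof has two parts. We first show that a corrupted party can keep a choice of values open, to be made after the coins are seen, only a constant number of times in the whole execution. We then construct a coin that withstands a constant fraction of values fixed in advance, together with nearly linearly many such open choices.
\end{abstract}

\section{Introduction}

Suppose that each of $n$ parties holds a bit, and that they wish to agree on a single bit by exchanging messages in synchronous rounds. An adversary controls up to $t$ of them, and may have them send different messages to different recipients. The remaining parties must all reach the same decision. If they all start with the same bit, they must decide on that bit. This is the Byzantine agreement problem. Without signatures it is solvable exactly when $t<n/3$~\cite{PSL80}.

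Deterministic protocols need $t+1$ rounds~\cite{FL82}. Randomized protocols can be much faster~\cite{Ben83,Rab83}, and how much faster depends on what the adversary knows. If the channels are private, a constant expected number of rounds suffices~\cite{FM97}. In the {\em full-information} model nothing is private. There, $O(\log n)$ rounds suffice for $t\le(1/3-\e)n$ if the corrupted parties are chosen before the execution starts~\cite{BPV06,GPV06}. If instead the adversary may look at the coins of a round and then corrupt parties before their messages are delivered, then $\Omega(t/\sqrt{n\log n})$ rounds are necessary~\cite{BB98}.

\paragraph{Non-rushing adversaries}
Our subject is the adversary that has full information and corrupts adaptively, but learns each coin one round late. At the start of a round it knows every earlier coin and message. It then chooses whom to corrupt and what the corrupted parties will send. Only after this are the coins of the round tossed. Such an adversary is called {\em non-rushing}. It describes a network in which nothing stays secret, but in which a message cannot be received and answered within the round in which it is sent.

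Chor and Coan~\cite{CC85} showed that $O(1+t/\log n)$ expected rounds suffice against this adversary. For $t=\Theta(n)$ this saves only a logarithmic factor over deterministic protocols. The lower bound of~\cite{BB98} does not apply, so it is natural to ask whether polylogarithmically many rounds are enough.

The usual routes to fast agreement are closed. Secret sharing needs private channels. An elected leader or small committee is corrupted before it can speak again. Electing a leader by the smallest random ticket, sent together with the leader's coin, works against omission faults~\cite{CMS89}. It fails here because a Byzantine party can always claim the smallest ticket.

\paragraph{Our results}
We answer the question in the affirmative, at optimal resilience. To the best of our knowledge, no protocol with $o(n/\log n)$ expected rounds was previously known in this model for any constant fraction of faults. Dufoulon and Pandurangan~\cite{DP25} obtain $O(\min\{t^2\log n/n,\ t/\log n\})$ rounds, even against rushing, which improves on~\cite{CC85} only for sublinear $t$. Robinson, Scheideler and Setzer~\cite{RSS18} show that a late adversary permits almost-everywhere consensus in logarithmic time. Their adversary blocks parties and cannot make them lie.

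Throughout, $t=\lfloor (n-1)/3\rfloor$. The model is defined in Section~\ref{sec:defs}, and the bounds are collected in Table~\ref{tab} of the Appendix.

\begin{theorem}[Expected time]\label{thm:main}
There is a Byzantine agreement protocol that tolerates $t$ corruptions by an adaptive, non-rushing, full-information adversary and halts in $O(\log n)$ expected rounds. Agreement and validity hold in every execution. The computation and communication in each round are polynomial in $n$.
\end{theorem}

The running time of this protocol has an exponential tail, and it adapts to the number of faults.

\begin{theorem}[High probability, and fewer faults]\label{thm:tail}
Suppose that the adversary never corrupts more than $f\le t$ parties. For every $\eta\in(0,1/2)$, with probability at least $1-\eta$ the protocol of Theorem~\ref{thm:main} halts within
\[
O\Big(\frac fn\,\log n\,\log\log n+\log\frac1\eta\Big)
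\]
rounds. The protocol does not need to know $f$ or $\eta$.
\end{theorem}

In particular, the expected number of rounds is constant when $f\le n/(\log n\log\log n)$. Both theorems rest on the following statement, which does not mention networks. In it, the inputs in $G$ are random, the inputs in $Q$ are picked afterwards from short lists prepared in advance, and all other inputs are fixed in advance.

\begin{theorem}[The coin]\label{thm:coin}
Fix an integer $K\ge2$ and let $c=1/(1000K)$. For all sufficiently large $n$ there are a finite abelian group $V$, whose elements have $(\log n)^{O(1)}$ bits, and a polynomial-time computable function $\Phi:V^n\to\{0,1\}$ with the following property.

Let $G,Q\subseteq[n]$ be disjoint, with $|G|\ge n/5$ and $|Q|\le cn/\ln n$. For each $j\notin G$ fix a nonempty set $S_j\subseteq V$, with $|S_j|\le K$ if $j\in Q$ and $|S_j|=1$ otherwise. Draw $v_j\in V$ uniformly and independently for $j\in G$. Then for each $b\in\{0,1\}$, with probability at least
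\[
\tfrac13\,(\ln n)^{-|Q|\ln n/(2cn)},
\]
we have $\Phi(v_1,\dots,v_n)=b$ simultaneously for all choices of $v_j\in S_j$, $j\notin G$.
\end{theorem}

Finally we recall a lower bound. Up to constants it is due to Karlin and Yao~\cite{KY86} and to Chor, Merritt and Shmoys~\cite{CMS89}. We include a proof only to make clear that it holds in our model.

\begin{theorem}[Known lower bound]\label{thm:lower}
Let $1\le r\le t$. For every protocol there are inputs and a non-rushing adversary such that, with probability at least $\frac12(12r)^{-(r+1)}$, the honest parties have not reached a valid common decision by the end of round $r$.
\end{theorem}

By Theorems~\ref{thm:tail} and~\ref{thm:lower}, the number of rounds needed to agree with probability $1-1/n$ lies between $\Omega(\log n/\log\log n)$ and $O(\log n\log\log n)$. We do not prove a matching lower bound for the {\em expected} number of rounds.

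\paragraph{Outline of proof techniques}
Following~\cite{Ben83,Rab83,FM97}, we reduce agreement to tossing a coin that takes each value, at all honest parties at once, with noticeable probability. To toss it, every party sends a random value to everyone, and in the next round all parties echo what they received. The adversary's values are sent before it sees the honest ones, but its echoes are sent afterwards. So if a corrupted sender divides the honest parties between several values, the echoes let the adversary choose among those values with full knowledge. We say that such a sender holds an {\em option}.

The first part of the proof limits the supply of options. To obtain one, a sender must give inconsistent values to a constant fraction of the parties who still trust it. It then loses their trust {\em whether or not the option is used}. A sender with many accusers is excluded from the coin. False accusations may exclude most of the honest parties as well, but at least $n/5$ uncorrupted senders always remain. Hence there are only $O(n)$ options in the whole execution, and each must be obtained before the coins it concerns are seen. Charging inconsistencies to the parties that cause them is a familiar idea, as in dispute control~\cite{BH06} and iterated gradecast~\cite{BDH10}. Here it is essential to charge for the mere possibility of an inconsistency.

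The second part is Theorem~\ref{thm:coin}. Many small committees each throw a ball into a bin, and the bin is the sum of numbers supplied by the members. One random member makes the ball uniform, whatever the others have fixed in advance. We choose the number of bins so that only a few stay empty, and the coin is the parity of the first empty bin. An adversary who could aim a ball after the fact would simply fill that bin. An option, however, offers only a few positions, chosen blindly, and these are unlikely to include it. The use of bins recalls Feige's lightest-bin protocol~\cite{Fei99}, and letting a rare event decide the outcome recalls the resilient functions of Ajtai and Linial~\cite{AL93}. Summing contributions so that one honest contribution suffices is standard; see~\cite{FM97}.

To spoil a toss with near certainty, the adversary must therefore spend $\Omega(n/\log n)$ options. It can afford this only $O(\log n)$ times.

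\paragraph{Outline}
Section~\ref{sec:defs} fixes the model and recalls two standard tools. Section~\ref{sec:coin} proves Theorem~\ref{thm:coin}. Section~\ref{sec:main} describes the protocol and proves Theorems~\ref{thm:main} and~\ref{thm:tail}. Section~\ref{sec:conc} lists open questions. The Appendix contains a table of parameters and the proof of Theorem~\ref{thm:lower}.

\section{Definitions and Notation}\label{sec:defs}

The parties are the elements of $[n]=\{1,\dots,n\}$. By our choice of $t$ we have $3t+1\le n\le3t+3$. We write $L=\ln n$. We assume that $n$ exceeds a sufficiently large constant; for smaller $n$ the deterministic protocol of~\cite{PSL80} takes $O(1)$ rounds.

\medskip\noindent{\bf Parties:}
Every two parties are joined by an authenticated channel. In each round a party may toss fresh coins, send a message to each party, receive the messages sent to it in that round, and update its state. Sending ``to all'' includes sending to oneself.

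\medskip\noindent{\bf Adversary:}
At the start of each round the adversary is given the inputs and all coins and messages of earlier rounds. It may corrupt further parties, up to $t$ in total, and it fixes all messages that corrupted parties send in this round. The uncorrupted parties then toss their coins and send their messages. The adversary is computationally unbounded. When proving upper bounds we may fix its coins and take it to be deterministic.

A party is {\em correct in round $r$} if it has not been corrupted when the coins of round $r$ are tossed. Such a party follows the protocol to the end of that round. A party is {\em honest} if it is never corrupted. Every execution has at least $n-t\ge2t+1$ honest parties. Since the honest set depends on the future, we use it only in arguments that hold separately for each execution.

\medskip\noindent{\bf Requirements:}
Each party has an input bit and decides at most once. {\em Agreement} means that no two honest parties decide differently. {\em Validity} means that if all honest parties have input $b$, then none of them decides $1-b$. The protocol {\em halts} when all honest parties have decided and stopped.

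\begin{remark}
Our protocol tosses coins in only one round out of five. In the other four the adversary can predict all messages, so the ban on rushing is needed only in the tossing rounds.
\end{remark}

\noindent{\bf Expanders:}
For every $\lambda>0$ there is a constant $D$ such that, for all large $n$, one can construct in polynomial time a $D$-regular graph on $[n]$ whose random-walk matrix has all nontrivial eigenvalues at most $\lambda$ in absolute value~\cite{Alo21}.

\medskip\noindent{\bf Reliable broadcast:}
We use Bracha's protocol~\cite{Bra87}. An {\em instance} has a designated sender, who starts it by sending a value to all. Each party applies the following rules. Each rule fires at most once per instance, and the resulting message is sent in the next round.
\begin{itemize}
\item On first receiving a value $u$ from the sender, send $(\mathsf{relay},u)$ to all.
\item On having $(\mathsf{relay},u)$ from $n-t$ parties, or $(\mathsf{ready},u)$ from $t+1$ parties, send $(\mathsf{ready},u)$ to all.
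\item On having $(\mathsf{ready},u)$ from $2t+1$ parties, {\em deliver} $u$.
\end{itemize}
We count only deliveries by parties that are correct at the time.

\begin{lemma}[Bracha]\label{lem:rb}
In each instance the following hold.
\begin{enumerate}
\item[(i)] At most one value is ever delivered, and the sender sent that value earlier in this instance.
\item[(ii)] If the sender is correct in round $r$ and starts the instance with $u$ in that round, then every party correct in round $r+2$ has delivered $u$ by the end of round $r+2$.
\item[(iii)] If $u$ is delivered in round $r$, then every party correct in round $r+1$ has delivered $u$ by the end of round $r+1$.
\end{enumerate}
\end{lemma}
{\em Proof:}
The first honest party to send $(\mathsf{ready},u)$ must have seen $n-t$ relays of $u$. Any two sets of $n-t$ parties share an honest party, who relays only one value, received from the sender. So all honest $\mathsf{ready}$ messages carry the same value, and the sender sent it. A delivery requires $t+1$ honest $\mathsf{ready}$ messages, which gives (i). Those messages reach everyone by round $r$, so all honest parties send $\mathsf{ready}$ by round $r+1$. This gives (iii). In (ii), all honest parties relay $u$ in round $r+1$ and send $(\mathsf{ready},u)$ by round $r+2$. \QED

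\section{Proof of Theorem~\ref{thm:coin}}\label{sec:coin}

Take a $D$-regular expander on $[n]$ with $\lambda=1/(20K)$. Put
\[
d=\lceil50\ln L\rceil,\qquad M=nD^{d-1},\qquad T=\Big\lfloor\frac{M}{\ln(M/L^2)}\Big\rfloor .
\]
Both $D^d$ and $K^d$ are $L^{O(1)}$. Hence $T=(1+o(1))M/L$ and $M/T=\ln(M/L^2)+o(1)$. It follows that
\begin{equation}\label{eq:T}
M/T\le2L\qquad\text{and}\qquad T(1-1/T)^M=(1+o(1))L .
\end{equation}

A {\em committee} is a walk $\pi=(j_1,\dots,j_d)$ in the graph, so there are $M$ committees. Committee $\pi$ has $d$ {\em seats}, and its $i$th seat is held by party $j_i$. Each party holds exactly $dD^{d-1}$ seats in total. We let $V=\Z_T^{dD^{d-1}}$, so that a value $v_j\in V$ assigns one element of $\Z_T$ to each seat held by $j$.

Given $v_1,\dots,v_n$, the {\em ball} of a committee is the sum in $\Z_T$ of the elements assigned to its seats. A {\em bin} $x\in\{0,\dots,T-1\}$ is {\em empty} if no ball equals $x$. We define $\Phi(v_1,\dots,v_n)$ to be the parity of the smallest empty bin, or $0$ if no bin is empty. This is computable in polynomial time.

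The analysis uses a weighted form of the expander hitting bound of~\cite{AKS87}.

\begin{lemma}\label{lem:walk}
Let $w:[n]\to[0,W]$ have mean $\mu$, let $(j_1,\dots,j_d)$ be a uniformly random committee, and let $1\le i_1<\dots<i_m\le d$. Then
\[
\Ex\prod_{s=1}^m w(j_{i_s})\ \le\ \mu\prod_{s=1}^{m-1}\big(\mu+W\lambda^{i_{s+1}-i_s}\big).
\]
\end{lemma}
{\em Proof:}
Use the inner product given by the uniform measure on $[n]$. Let $A$ be the random-walk matrix, $J$ the projection onto constants, and $B$ the diagonal matrix with entries $\sqrt{w(j)}$. The expectation equals
\[
\big\langle B\mathbf1,\ (BA^{i_2-i_1}B)\cdots(BA^{i_m-i_{m-1}}B)\,B\mathbf1\big\rangle .
\]
We have $\|B\mathbf1\|^2=\|BJB\|=\mu$ and $\|B(A^g-J)B\|\le W\lambda^g$ for every $g\ge1$. The bound follows. \QED

Now fix $G$, $Q$, the sets $S_j$ and the bit $b$. Let $\e=|Q|/n\le c/L$, and let $q(\pi)$ be the number of seats of $\pi$ held by members of $Q$. We call a committee
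\begin{itemize}
\item {\em captured} if it has no member in $G$;
\item {\em tainted} if it has a member in $G$ and $q(\pi)\ge1$;
\item {\em clean} if it has a member in $G$ and $q(\pi)=0$.
\end{itemize}
Let $\Sigma_\pi\subseteq\Z_T$ be the set of possible sums over the seats of $\pi$ held outside $G$, as the values $v_j$ range over the sets $S_j$. This set is not random, and $|\Sigma_\pi|\le K^{q(\pi)}$. The ball of a captured committee lies in $\Sigma_\pi$. The ball of any other committee lies in $u_\pi+\Sigma_\pi$, where $u_\pi$ is the sum over its seats held in $G$. Distinct seats use distinct coordinates, so the variables $u_\pi$ are independent and uniform in $\Z_T$.

\begin{claim}\label{cl:count}
We have
\[
\sum_{\pi\ \mathrm{captured}}|\Sigma_\pi|\le M/L^5
\qquad\text{and}\qquad
\sum_{\pi\ \mathrm{tainted}}|\Sigma_\pi|\le2Kd\e M .
\]
\end{claim}
{\em Proof:}
For the first sum, let $w$ be $0$ on $G$, $K$ on $Q$ and $1$ elsewhere. Its mean is at most $4/5+K\e\le0.85$, and $K\lambda=0.05$. Applying Lemma~\ref{lem:walk} to all $d$ positions bounds the sum by $0.9^dM\le M/L^5$.

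The second sum is at most
\[
M\sum_{\emptyset\ne I\subseteq[d]}K^{|I|}\Pr[\,j_i\in Q\text{ for all }i\in I\,].
\]
Describe $I$ by its first element and its successive gaps, and apply Lemma~\ref{lem:walk} to the indicator of $Q$. The expression is then at most
\[
M\cdot dK\e\sum_{m\ge0}\Big(K\sum_{g=1}^d(\e+\lambda^g)\Big)^m .
\]
The ratio of this series is at most $Kd\e+K\lambda/(1-\lambda)\le1/2$. \QED

We first throw the clean balls. Their positions do not depend on the choices from the sets $S_j$, and they are independent and uniform. Let $E$ be the set of bins that they miss. Let $Z$ be the union of the sets $\Sigma_\pi$ over the captured committees. The set $Z$ is not random, and $|Z|\le2T/L^4$ by Claim~\ref{cl:count} and~\eqref{eq:T}.

\begin{claim}\label{cl:clean}
With probability at least $1/3$, the set $E$ is nonempty and its minimum has parity $b$ and lies outside $Z$.
\end{claim}
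{\em Proof:}
Let $M_0$ be the number of clean committees. At most $M/L^5$ committees are captured, and at most $d\e M$ meet $Q$. So
\[
(M-M_0)/T\le2/L^4+2dc\le\tfrac14\ln L .
\]
Let $\nu=\Ex|E|=T(1-1/T)^{M_0}$. By~\eqref{eq:T} and the inequality $1-y\ge e^{-2y}$ for $0\le y\le1/2$, we get $L/2\le\nu\le L^2$. Moreover,
\[
\Ex|E|^2=\nu+T(T-1)(1-2/T)^{M_0}\le\nu+\nu^2 .
\]
By Cauchy--Schwarz, $\Pr[E\ne\emptyset]\ge\nu/(1+\nu)=1-o(1)$.

Let $p_x$ be the probability that $E$ is nonempty with minimum $x$. Then $p_x\le\Pr[x\in E]=\nu/T$. By symmetry between the bins $x$ and $x+1$,
\[
p_{x+1}\le\Pr[\,0,\dots,x-1\notin E\text{ and }x+1\in E\,]=p_x .
\]
Hence the sums of $p_x$ over even and over odd $x$ differ by at most $p_0\le\nu/T$. The probability in the claim is therefore at least
\[
\tfrac12\Pr[E\ne\emptyset]-(|Z|+1)\nu/T=\tfrac12-o(1).
\]
\QED

Condition on an outcome of the clean balls as in Claim~\ref{cl:clean}, and let $x=\min E$. The variables $u_\pi$ of the tainted committees are still independent and uniform, and $|\Sigma_\pi|\le K^d\le T/2$. So the probability that $x\notin u_\pi+\Sigma_\pi$ for every tainted $\pi$ is
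\[
\prod_{\pi\ \mathrm{tainted}}\Big(1-\frac{|\Sigma_\pi|}{T}\Big)
\ \ge\ \exp(-4Kd\e M/T)\ \ge\ \exp(-8Kd\e L)\ \ge\ L^{-\e L/(2c)} .
\]
The last step uses $d\le51\ln L$ and $408K\le1/(2c)$.

Suppose that this event occurs, and consider any choice of the values $v_j\in S_j$. Every bin below $x$ holds a clean ball, and bin $x$ holds no clean, captured or tainted ball. Thus $\Phi$ equals the parity of $x$, which is $b$. This proves Theorem~\ref{thm:coin}. \QED

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:tail}}\label{sec:main}

Let $V$, $\Phi$ and $c$ be given by Theorem~\ref{thm:coin} with $K=26$. We use three thresholds:
\[
a=\lfloor t/8\rfloor,\qquad \theta=t+a,\qquad \rho=\lceil3t/4\rceil .
\]
For large $n$ they satisfy
\begin{equation}\label{eq:par}
n/a\le25\qquad\text{and}\qquad n-t-\rho-a\ge\theta .
\end{equation}
The second inequality follows from $\rho+2a\le t+1$ and $n\ge3t+1$.

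Each party $p$ keeps a bit $x_p$, initially its input, and a {\em blacklist} $B_p\subseteq[n]$, initially empty. It is the designated sender of exactly $t$ instances of reliable broadcast, whose values are names of parties. The messages of all instances are handled in every round, alongside the steps below. For now we let the parties run forever, and we add a stopping rule at the end.

\medskip\noindent{\bf The protocol.} Party $p$ repeats the following phase of five rounds.
\begin{enumerate}
\item {\em Accuse.} For each $j$ added to $B_p$ in the previous phase, start an unused instance with the value $j$.

\item {\em Vote.} Send $x_p$ to all. If some bit is received from at least $n-t$ parties, let $y_p$ be that bit. Otherwise let $y_p=\bot$.

\item {\em Confirm.} Send $y_p$ to all. If a bit $b$ is received from at least $t+1$ parties, set $x_p=b$ and become {\em locked} for this phase. If $b$ is received from at least $2t+1$ parties, also decide $b$, unless already decided.

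At the end of this round, let the {\em excluded set} $X_p$ consist of the names that $p$ has so far delivered in instances of at least $\rho$ distinct senders.

\item {\em Toss.} Draw $v_p\in V$ uniformly and send it to all. Let $v_{j\to p}$ be the value received from $j$. A missing or malformed value is read as $0$.

\item {\em Echo.} For each $j$, send to all an {\em echo} for $j$, namely $\bot$ if $j\in B_p$ and $v_{j\to p}$ otherwise. A missing or malformed echo is read as $\bot$. Then do the following.
\begin{enumerate}
\item For each $j$, if $j\notin X_p$ and some element of $V$ was echoed for $j$ by at least $\theta$ parties, let $z_p(j)$ be the lexicographically first such element. Otherwise let $z_p(j)=0$.
\item If not locked, set $x_p=\Phi(z_p(1),\dots,z_p(n))$.
\item Add to $B_p$ every $j\notin B_p$ for which at least $t+1$ echoes differ from $v_{j\to p}$. Here $\bot$ counts as different.
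\end{enumerate}
\end{enumerate}

We first check that the voting steps are safe. We then bound the total number of options, show that all other senders are committed to a single value, and apply Theorem~\ref{thm:coin}.

\medskip\noindent{\bf Safety.} The following lemma is standard.

\begin{lemma}\label{lem:vote}
For every phase $k$ the following hold.
\begin{enumerate}
\item[(i)] There is a bit $b_k$, determined by the end of Step~2, such that every party that is correct in Step~3 and becomes locked sets $x_p=b_k$.
\item[(ii)] If all honest parties start the phase with the bit $b$, then they all lock on $b$, and those still undecided decide $b$.
\item[(iii)] If a party correct in Step~3 decides $b$, then all honest parties lock on $b$.
\end{enumerate}
\end{lemma}
{\em Proof:}
Two sets of $n-t$ parties share an honest party. So the values $y_p\ne\bot$ of the parties correct in Step~2 are all equal. Let $b_k$ be this bit, or $0$ if there is none. Any $t+1$ confirmations include an honest one, which gives (i). In (ii), every honest party receives $b$ at least $n-t$ times in Step~2 and again in Step~3. In (iii), at least $t+1$ of the $2t+1$ confirmations are honest and reach everyone. \QED

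Validity follows from (ii). For agreement, let $k_0$ be the first phase in which a correct party decides. By (i), all decisions in that phase equal $b_{k_0}$. By (iii) and (ii), all remaining honest parties decide $b_{k_0}$ in phase $k_0+1$.

\medskip\noindent{\bf Counting options.}
Let $U_k$ be the set of parties that are correct in Step~4 of phase $k$. These sets decrease with $k$, and each contains all honest parties.

\begin{lemma}\label{lem:blame}
If a party that is correct in Step~5 of phase $k$ blacklists $j$ in that step, then $j\notin U_k$.
\end{lemma}
{\em Proof:}
We use induction on $k$. Let $j\in U_k$. By induction, no honest party blacklisted $j$ in an earlier phase. Every party receives $v_j$ in Step~4, and every honest party echoes it. So at most $t$ echoes differ from $v_j$. \QED

In particular, a correct party blacklists at most $t$ parties and never runs out of instances.

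Let $\mathcal H_k$ be the history up to and including the adversary's move in Step~4 of phase $k$. It does not include the coins of that step. It determines $U_k$, $b_k$, and the sets $B_p$ and $X_p$ for $p\in U_k$. Since the adversary is non-rushing, {\em it also determines the values $v_{j\to p}$ for all $j\notin U_k$}. Below, $B_p$ and $X_p$ denote these sets as they stand in Step~4 of phase $k$.

For $j\notin U_k$ and $v\in V$, define
\[
R_k(j)=\{p\in U_k: j\notin B_p\},\qquad
h_k(j,v)=|\{p\in R_k(j): v_{j\to p}=v\}| .
\]
A party $j\notin U_k$ {\em equivocates} in phase $k$ if
\[
|R_k(j)|-\max_v h_k(j,v)\ge a .
\]
A party $j\in[n]$ is {\em split} in phase $k$ if $j\in X_p$ for some but not all $p\in U_k$. Put
\[
Q_k=\{j: j\text{ equivocates or is split in phase }k\},\qquad
G_k=\{j\in U_k: j\notin X_p\text{ for all }p\in U_k\}.
\]
These two sets are disjoint, and both are determined by $\mathcal H_k$.

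\begin{lemma}\label{lem:budget}
In every execution with at most $f\le t$ corruptions,
(i) $|G_k|\ge n/5$ for all $k$, and
(ii) $\sum_k|Q_k|\le28f$.
\end{lemma}
{\em Proof:}
(i) Let $j\in U_k\setminus G_k$. By the end of Step~3 of phase $k$, the name $j$ has been delivered in at least $\rho$ instances. By Lemmas~\ref{lem:rb}(i) and~\ref{lem:blame}, none of these instances has its sender in $U_k$. The parties outside $U_k$ own at most $t^2$ instances, and each instance delivers at most one name. Hence $|U_k\setminus G_k|\le t^2/\rho\le4t/3$, and
\[
|G_k|\ge n-7t/3>2n/9>n/5 .
\]

(ii) We first count splits. Suppose that $j\in X_p$ for some $p\in U_k$. By Lemma~\ref{lem:rb}(iii), every correct party excludes $j$ in every later phase. So each party is split at most once. If an honest party is ever split, its name is delivered in at least $\rho$ instances. By Lemmas~\ref{lem:rb}(i) and~\ref{lem:blame}, their senders are not honest. There are at most $ft$ such instances, so at most $ft/\rho\le4f/3$ honest parties are ever split. Including the corrupted parties, there are at most $7f/3$ splits.

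We next count equivocations. Let $j\notin U_k$, and note that $R_{k+1}(j)\subseteq R_k(j)$. Let $p,p'\in R_{k+1}(j)$. Neither of them blacklisted $j$ in phase $k$. So at most $t$ honest echoes for $j$ in that phase differ from $v_{j\to p}$, and at most $t$ differ from $v_{j\to p'}$. There are at least $2t+1$ honest parties, and each sends the same echo to $p$ and $p'$. Therefore $v_{j\to p}=v_{j\to p'}$. This shows that
\[
|R_{k+1}(j)|\le\max_v h_k(j,v).
\]
Each equivocation by $j$ thus shrinks $R_k(j)$ by at least $a$, so $j$ equivocates at most $n/a\le25$ times. In total, $\sum_k|Q_k|\le25f+7f/3\le28f$. \QED

\noindent{\bf What the adversary can still change.}
The next lemma accounts for everything the adversary can do after seeing the coins, including new corruptions.

\begin{lemma}\label{lem:lists}
Fix $\mathcal H_k$ and the values $v_j$ for $j\in U_k\setminus G_k$. These determine nonempty sets $S_j\subseteq V$ for $j\notin G_k$, with $|S_j|\le26$ for $j\in Q_k$ and $|S_j|=1$ otherwise, such that the following holds. Whatever values the parties in $G_k$ draw, and whatever the adversary does next, every party $p$ that is correct in Step~5 obtains
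\[
z_p(j)=v_j\ \text{ for }j\in G_k,\qquad z_p(j)\in S_j\ \text{ for }j\notin G_k .
\]
\end{lemma}
{\em Proof:}
Every such $p$ lies in $U_k$. Suppose first that $j\in U_k$. By Lemma~\ref{lem:blame}, all honest parties echo $v_j$. So $v_j$ gets at least $n-t\ge\theta$ echoes, and any other value gets at most $t<\theta$. Thus $z_p(j)$ equals $v_j$ if $j\notin X_p$, and $0$ otherwise. This proves the statement for $j\in G_k$. For the other $j\in U_k$, take $S_j=\{0,v_j\}$ if $j$ is split, and $S_j=\{0\}$ if all of $U_k$ excludes $j$.

Now let $j\notin U_k$. A value $v$ with $\theta=t+a$ echoes has at least $a$ honest echoes, so
\begin{equation}\label{eq:cand}
h_k(j,v)\ge a .
\end{equation}
At most $n/a\le25$ values satisfy~\eqref{eq:cand}. If $j\in Q_k$, let $S_j$ consist of these values and $0$. If $j\notin Q_k$ and all of $U_k$ excludes $j$, let $S_j=\{0\}$.

In the remaining case, $j$ does not equivocate and no party of $U_k$ excludes it. Every $p\in U_k$ with $j\in B_p$ started an instance with the value $j$ no later than Step~1 of phase $k$. By Lemma~\ref{lem:rb}(ii), all of $U_k$ delivered these accusations by the end of Step~3. Since $j$ is not excluded, $|U_k\setminus R_k(j)|<\rho$.

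Let $v^*$ maximize $h_k(j,\cdot)$. Since $j$ does not equivocate, fewer than $a$ parties of $R_k(j)$ received a value other than $v^*$. So no other value satisfies~\eqref{eq:cand}. Also, by~\eqref{eq:par}, at least $n-t-\rho-a\ge\theta$ honest parties echo $v^*$. Hence $z_p(j)=v^*$, and we take $S_j=\{v^*\}$. \QED

\noindent{\bf Running time.}
Call phase $k$ {\em successful} if all parties correct in Step~5 end the phase with the same bit. By Lemma~\ref{lem:vote}(ii), all honest parties have then decided by the end of phase $k+1$.

\begin{claim}\label{cl:success}
Let $0<s\le cn/L$ and $\gamma(s)=\frac13L^{-sL/(2cn)}$. Conditioned on any $\mathcal H_k$ with $|Q_k|\le s$, phase $k$ is successful with probability at least $\gamma(s)$.
\end{claim}
{\em Proof:}
Condition also on the values $v_j$ for $j\in U_k\setminus G_k$. The values $v_j$ for $j\in G_k$ remain independent and uniform. By Lemma~\ref{lem:budget}(i) we may apply Theorem~\ref{thm:coin} to $G_k$, $Q_k$, the sets of Lemma~\ref{lem:lists}, and the bit $b_k$. With probability at least $\gamma(s)$, every party correct in Step~5 has $\Phi(z_p(1),\dots,z_p(n))=b_k$. The unlocked parties then adopt $b_k$, and the locked parties already hold it by Lemma~\ref{lem:vote}(i). \QED

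Fix $s$, and call phase $k$ {\em light} if $|Q_k|\le s$. By Lemma~\ref{lem:budget}(ii), at most $28f/s$ phases are not light. The history $\mathcal H_k$ determines whether phase $k$ is light and which earlier phases were successful. Applying Claim~\ref{cl:success} to the light phases in turn, the first $m$ of them all fail with probability at most $(1-\gamma(s))^m$. So the index $N$ of the first successful phase satisfies, for every integer $m\ge0$,
\begin{equation}\label{eq:time}
\Pr[\,N>28f/s+m\,]\le(1-\gamma(s))^m,
\qquad\text{and hence}\qquad
\Ex N\le\frac{28f}{s}+\frac1{\gamma(s)} .
\end{equation}

We now add the stopping rule: a party that decides in phase $k$ stops at the end of phase $k+1$. If $k_0$ is the first phase in which a correct party decides, the rule changes nothing until the end of phase $k_0+1$. By then all honest parties have decided. Since $k_0\le N+1$, the protocol halts within $N+3$ phases, that is, within $5(N+3)$ rounds.

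Take $s=cn/L$ and $f=t$ in~\eqref{eq:time}. Then $\Ex N\le28L/(3c)+3\sqrt L=O(\log n)$. In each round a party handles $nt$ broadcast instances and at most $n^2$ elements of $V$, and evaluates $\Phi$ at most once. So computation and communication are polynomial. This proves Theorem~\ref{thm:main}.

Take instead $s=cn/(L\ln L)$. Then $\gamma(s)=\frac13e^{-1/2}>\frac15$, and~\eqref{eq:time} with $m=\lceil5\ln(1/\eta)\rceil$ proves Theorem~\ref{thm:tail}. The parameter $s$ appears only in the analysis, so one protocol satisfies both theorems. \QED

\section{Conclusion}\label{sec:conc}

Against an adaptive full-information adversary, a delay of one round in learning the coins reduces the time for Byzantine agreement from polynomial to logarithmic. This holds at optimal resilience and with an efficient protocol. For agreement with high probability, the round complexity is now determined up to a factor $O((\log\log n)^2)$.

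Two questions remain. The first is to remove that factor. The second is whether the expected number of rounds must grow with $n$ when $t=\Theta(n)$; Theorem~\ref{thm:lower} does not rule out a constant. By Lemmas~\ref{lem:budget} and~\ref{lem:lists}, a constant would follow from a version of Theorem~\ref{thm:coin} that has constant success probability for $|Q|$ up to a small constant times $n$. We do not know whether such a function exists.

\begin{thebibliography}{99}

\bibitem{AKS87} M. Ajtai, J. Koml\'os and E. Szemer\'edi. Deterministic simulation in LOGSPACE. In {\em STOC}, 1987.

\bibitem{AL93} M. Ajtai and N. Linial. The influence of large coalitions. {\em Combinatorica}, 13, 1993.

\bibitem{Alo21} N. Alon. Explicit expanders of every degree and size. {\em Combinatorica}, 41, 2021.

\bibitem{BB98} Z. Bar-Joseph and M. Ben-Or. A tight lower bound for randomized synchronous consensus. In {\em PODC}, 1998.

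\bibitem{BH06} Z. Beerliov\'a-Trub\'iniov\'a and M. Hirt. Efficient multi-party computation with dispute control. In {\em TCC}, 2006.

\bibitem{Ben83} M. Ben-Or. Another advantage of free choice: completely asynchronous agreement protocols. In {\em PODC}, 1983.

\bibitem{BDH10} M. Ben-Or, D. Dolev and E. N. Hoch. Simple gradecast based algorithms. Brief announcement in {\em DISC}, 2010.

\bibitem{BPV06} M. Ben-Or, E. Pavlov and V. Vaikuntanathan. Byzantine agreement in the full-information model in $O(\log n)$ rounds. In {\em STOC}, 2006.

\bibitem{Bra87} G. Bracha. Asynchronous Byzantine agreement protocols. {\em Information and Computation}, 75, 1987.

\bibitem{CC85} B. Chor and B. A. Coan. A simple and efficient randomized Byzantine agreement algorithm. {\em IEEE Transactions on Software Engineering}, 11, 1985.

\bibitem{CMS89} B. Chor, M. Merritt and D. B. Shmoys. Simple constant-time consensus protocols in realistic failure models. {\em Journal of the ACM}, 36, 1989.

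\bibitem{DP25} F. Dufoulon and G. Pandurangan. Improved Byzantine agreement under an adaptive adversary. In {\em PODC}, 2025.

\bibitem{Fei99} U. Feige. Noncryptographic selection protocols. In {\em FOCS}, 1999.

\bibitem{Fek90} A. D. Fekete. Asymptotically optimal algorithms for approximate agreement. {\em Distributed Computing}, 4, 1990.

\bibitem{FM97} P. Feldman and S. Micali. An optimal probabilistic protocol for synchronous Byzantine agreement. {\em SIAM Journal on Computing}, 26, 1997.

\bibitem{FL82} M. J. Fischer and N. A. Lynch. A lower bound for the time to assure interactive consistency. {\em Information Processing Letters}, 14, 1982.

\bibitem{GPV06} S. Goldwasser, E. Pavlov and V. Vaikuntanathan. Fault-tolerant distributed computing in full-information networks. In {\em FOCS}, 2006.

\bibitem{KY86} A. Karlin and A. C. Yao. Probabilistic lower bounds for Byzantine agreement. Unpublished manuscript.

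\bibitem{PSL80} M. Pease, R. Shostak and L. Lamport. Reaching agreement in the presence of faults. {\em Journal of the ACM}, 27, 1980.

\bibitem{Rab83} M. O. Rabin. Randomized Byzantine generals. In {\em FOCS}, 1983.

\bibitem{RSS18} P. Robinson, C. Scheideler and A. Setzer. Breaking the $\tilde\Omega(\sqrt n)$ barrier: fast consensus under a late adversary. In {\em SPAA}, 2018.

\end{thebibliography}

\appendix

\section{List of parameters of the protocols}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & Corruptions & Rounds & Guarantee \\ \hline
Chor and Coan~\cite{CC85} & $<n/3$ & $O(n/\log n)$ & in expectation \\ \hline
Theorem~\ref{thm:main} & $<n/3$ & $O(\log n)$ & in expectation \\ \hline
Theorem~\ref{thm:tail} & $\le n/(\log n\log\log n)$ & $O(1)$ & in expectation \\ \hline
Theorem~\ref{thm:tail} & $<n/3$ & $O(\log n\log\log n)$ & probability $1-1/n$ \\ \hline
Lower bound~\cite{KY86,CMS89} & $\lfloor(n-1)/3\rfloor$ & $\Omega(\log n/\log\log n)$ & probability $1-1/n$ \\ \hline
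\end{tabular}
\caption{Round complexity against an adaptive, non-rushing, full-information adversary. The constants in our bounds are large and have not been optimized.}
\label{tab}
\end{table}

\section{Proof of Theorem~\ref{thm:lower}}

We use a chain argument of the kind found in~\cite{CMS89,Fek90}. Partition the parties into $m$ groups of size at most $\lfloor t/r\rfloor$. Since $\lfloor t/r\rfloor\ge t/(2r)$ and $n\le6t$, we can take $m\le12r$. Give each party a separate random string for each round, and let $\omega$ denote all these strings. The adversary draws the strings of the corrupted parties itself.

A {\em configuration at time $i$} assigns to each party a state, which includes its input, as a function of the strings of the first $i$ rounds. For a configuration $C$, let $C^+$ be the result of one more round without faults. A set $F$ {\em realizes} $C$ if there are inputs and a non-rushing adversary, corrupting $F$ at the start, such that for every $\omega$ the parties outside $F$ reach the states given by $C$.

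We claim that for each $i\le r$ there is a sequence $C_0,\dots,C_\ell$ of configurations at time $i$, with $\ell=m^{i+1}$, that has two properties. First, $C_0$ and $C_\ell$ come from the fault-free executions with all inputs $0$ and all inputs $1$, respectively. Second, for each $u$ the configurations $C_{u-1}$ and $C_u$ differ on at most one group, and both are realized by a set $F_u$ that is a union of at most $i$ groups.

For $i=0$, change the inputs one group at a time. For the inductive step, let $C,C'$ be consecutive configurations that differ only on the group $P$ and are realized by $F$. For $0\le w\le m$, let $C^{(w)}$ agree with $(C')^+$ on the first $w$ groups and with $C^+$ on the others. These configurations lead from $C^+$ to $(C')^+$ one group at a time.

The set $F\cup P$ realizes each $C^{(w)}$, as follows. For $i$ rounds the adversary realizes $C$, letting the parties of $P\setminus F$ follow the protocol. In round $i+1$, each corrupted party sends to the first $w$ groups what it would send from $C'$, and to the other groups what it would send from $C$. Every uncorrupted party has the same state in $C$ and $C'$, so it reaches its state in $C^{(w)}$. The corrupted parties' messages depend only on earlier strings and on their own strings, so the adversary is non-rushing. Concatenating these sequences proves the claim.

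Now take $i=r$, so that $|F_u|\le t$ for all $u$. We have $2\ell$ choices of inputs and adversary, two for each $u$. Suppose that for some $\omega$ all of them lead to a valid common decision by round $r$.

The decisions in the two executions for $u$ are equal, because some party lies outside both $F_u$ and the group on which $C_{u-1}$ and $C_u$ differ. The decisions for $u$ and $u+1$ are equal, because some party lies outside $F_u\cup F_{u+1}$ and has the same state in both realizations of $C_u$. By validity, the decision is $0$ in $C_0$ and $1$ in $C_\ell$. This is a contradiction.

So for every $\omega$ at least one of the $2\ell$ choices fails. One of them therefore fails with probability at least $1/(2\ell)\ge\frac12(12r)^{-(r+1)}$. \QED

\end{document}
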